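\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A sharp Chern--Lashof sphere theorem in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Total absolute curvature, Sphere theorem, Klein model, Hyperbolic space}
\subjclass[2020]{53C40, 53C65, 52A55}

\begin{abstract}
We prove that a closed $n$-manifold immersed in $\Hy^N$ with total absolute curvature at most $3$ carries a Morse function with at most three critical points. Nothing is assumed about the codimension or the size of the immersion. For $n\geq3$ it follows that the manifold is homeomorphic to a sphere if the codimension is at most two, and in every codimension if $n\neq4,8,16$. The constant $3$ is optimal: every product of two spheres of total dimension $n\geq 3$ embeds in $\Hy^{n+1}$ with total absolute curvature arbitrarily close to $3$.
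\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Let $f$ be a smooth immersion of a closed connected manifold $M^n$ into an $N$-dimensional Riemannian manifold. Denote by $\mathcal B$ its unit normal bundle and by $\mathcal W_\xi$ the Weingarten map in the direction $\xi$. The total absolute curvature of $f$ is
\begin{equation}\label{tau}
\tau(f)=\frac{1}{|\Sp^{N-1}|}\int_{\mathcal B}|\det\mathcal W_\xi|\dd v_{\mathcal B}.
\end{equation}
For a hypersurface with Gauss curvature $K$ it equals $2|\Sp^n|^{-1}\int_M|K|\dd v$. In $\R^N$, the number $\tau(f)$ is the mean number of critical points of a height function. Hence
\begin{equation}\label{CL}
\tau(f)\geq\gamma(M)\geq\sum_i b_i(M),
\end{equation}
where $\gamma(M)$ is the least number of critical points of a Morse function on $M$ and the $b_i$ are the Betti numbers. This is the argument of Chern and Lashof \cite{CL57,CL58}. Together with Reeb's theorem it gives their sphere theorem: \emph{if $\tau(f)<3$, then $M$ is homeomorphic to $\Sp^n$.}

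The problem of extending these results to simply connected spaces of nonpositive curvature goes back to Willmore and Saleemi \cite{WS66}. In $\Hy^N$, Teufel \cite{T88} obtained a version of \eqref{CL} with a factor that tends to zero as the immersion becomes large. Some loss is unavoidable, since Langevin and Solanes \cite{LS03} found surfaces in $\Hy^3$ which violate \eqref{CL}; see also \cite{S07}. The Euclidean proof of the sphere theorem therefore breaks down, and one is left to ask whether the theorem itself survives. To our knowledge, for $n\geq3$ it was not known with any constant greater than $2$ in place of $3$. Our main result is the following.

\begin{thm}\label{thm1}
Let $f:M^n\to\Hy^N$, $N>n\geq2$, be a smooth immersion of a closed connected manifold.
\begin{itemize}
\item[(i)] If $\tau(f)\leq3$, then $\gamma(M)\leq3$.
\item[(ii)] If $\tau(f)\leq\frac52$, then $\gamma(M)=2$, and $M$ is homeomorphic to $\Sp^n$.
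\end{itemize}
\end{thm}

\begin{cor}\label{cor1}
Let $f$ be as in Theorem \ref{thm1}, with $n\geq3$ and $\tau(f)\leq3$. Then $M$ is homeomorphic to $\Sp^n$ in each of the following cases:
\begin{itemize}
\item[(i)] $n\neq4,8,16$;
\item[(ii)] $N-n\leq2$ or $N-n<\frac n2$.
\end{itemize}
In particular, a closed connected hypersurface immersed in $\Hy^{n+1}$, $n\geq3$, with
\[
\int_M|K|\dd v\leq\tfrac32|\Sp^n|
\]
is homeomorphic to $\Sp^n$.
\end{cor}

\begin{rem}
The sphere theorem with constant $3$ is not proved here for the manifolds with $\gamma(M)=3$. These are the Eells--Kuiper manifolds \cite{EK62}, which have the cohomology of a projective plane and exist only for $n=2,4,8,16$. For them we obtain only $\tau>\frac52$. Already in Euclidean space the Veronese embeddings of the projective planes have $\tau=3$.
\end{rem}

In $\R^N$ the condition $\gamma(M)\geq4$ forces $\tau\geq4$. In $\Hy^N$ the bound $\tau>3$ is the best possible one, even for embedded hypersurfaces.

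\begin{thm}\label{thm2}
Let $n\geq3$ and $1\leq k\leq n-1$. The infimum of $\tau$ over all smooth embeddings of $\Sp^k\times\Sp^{n-k}$ into $\Hy^{n+1}$ equals $3$, and it is not attained.
\end{thm}

Theorems of Chern--Lashof type are known for several modified curvature integrals. These are defined through parallel transport \cite{C67}, the normal exponential map (see the account of Koike's work in \cite{H18}), or horospheres \cite{BIR10}, and they differ from \eqref{tau}. For the integral \eqref{tau}, rigidity at the minimal value for surfaces in Cartan--Hadamard manifolds is studied in \cite{GHRS26}.

We divide $\tau$ into the total curvature of the convex hull $\Omega$ of $f(M)$ and a remainder. The first part is estimated in the Klein model, where the hyperbolic curvature measure is the Euclidean one with an explicit weight. For convex hypersurfaces this formula is found in Li--Zhang \cite{LZ22}; see also \cite{CH22}. The remainder is estimated by sweeping $M$ with the translates of a hyperplane along a geodesic. The main point is that, when $\Omega$ is long and has little curvature, the geodesic can be chosen close to $\Omega$ in a sense that does not depend on $N$.

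Section \ref{sec:2} contains two integral formulas for $\tau$ and the splitting just described. The curvature of the convex hull is estimated in Section \ref{sec:3}, and the remainder in Section \ref{sec:4}. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section \ref{sec:5}, and Theorem \ref{thm2} in Section \ref{sec:6}.

\section{Preliminaries}\label{sec:2}
We regard $\Hy^N$ as the sheet $\{\ip XX=-1,\ X_0>0\}$ in $\R^{N,1}$, where $\ip XY=-X_0Y_0+\sum_{i\geq1}X_iY_i$ in an orthonormal basis $e_0,\dots,e_N$. The de Sitter space is $d\Sp^N=\{\ip\xi\xi=1\}$. A dot denotes the Euclidean inner product, $\sigma$ is the uniform probability measure on $\Sp^{N-1}$, and $\E$ is the expectation over standard Gaussian vectors. We write $\kappa$ for the measure $|\Sp^{N-1}|^{-1}|\det\mathcal W_\xi|\dd v_{\mathcal B}$, so that $\tau(f)=\kappa(\mathcal B)$.

\subsection{Counting tangent hyperplanes}
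As in \cite{T88}, we use the Gauss map $\mathcal G:\mathcal B\to d\Sp^N$, $\mathcal G(p,\xi)=\xi$.

\begin{lem}\label{count}
Let $U\subset\Sp^{N-1}$ be open and let $\Xi:\R\times U\to d\Sp^N$ be a diffeomorphism onto an open set. Suppose that the induced metric is $-a^2\mathrm dt^2+b^2g_{\Sp^{N-1}}$ with positive functions $a,b$, and put $Y=a^{-1}\partial_t\Xi$. Then, for each Borel function $\chi\geq0$ on $\mathcal B$,
\begin{equation}\label{area}
\int_{\mathcal G^{-1}(\operatorname{Im}\Xi)}\chi\dd\kappa
=\int_U\ \sum_{(p,\xi):\ \xi\in\Xi(\R\times\{u\})}\chi\,\frac{b^{N-1}}{|\ip{f(p)}{Y}|}\dd\sigma(u).
\end{equation}
For almost every $u$, all terms of the sum have $\det\mathcal W_\xi\neq0$.
\end{lem}
\begin{proof}
Put $X=f(p)$. The differential of $\mathcal G$ is $-\mathcal W_\xi$ on horizontal vectors and the identity on vertical vectors. It thus takes values in the Euclidean space $\{X,\xi\}^\perp$ and has Jacobian $|\det\mathcal W_\xi|$. The differential of the coordinate $u$ is the orthogonal projection onto $\{Y,\xi\}^\perp$, followed by a similarity of ratio $1/b$. On $\{X,\xi\}^\perp$ this projection has Jacobian $|\ip XY|$. So $u\circ\mathcal G$ has Jacobian $|\det\mathcal W_\xi|\,|\ip XY|\,b^{1-N}$. The area formula and Sard's theorem finish the proof.
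\end{proof}

We use two such charts. In each of them the hyperplanes $\Xi(t,u)^\perp$, $t\in\R$, are the level sets of a submersion $F_u:\Hy^N\to\R$. The sum in \eqref{area} then runs over the critical points of $F_u\circ f$. At such a point the Hessian is a nonzero multiple of the second fundamental form in the direction $\xi$. Hence $F_u\circ f$ is a Morse function for almost every $u$.

\subsection{The Klein model}
The Klein coordinate with origin $e_0$ is $x=(X_1,\dots,X_N)/X_0$. Take $\Xi=\sinh t\,e_0+\cosh t\,u$ and $U=\Sp^{N-1}$. Then $b=\cosh t$ and $Y=\cosh t\,e_0+\sinh t\,u$. The equation $\ip\Xi X=0$ reads $u\cdot x=\tanh t$, and it gives $|\ip XY|^{-1}=\cosh t\sqrt{1-|x|^2}$. Thus \eqref{area} counts the critical points of the height function $u\cdot x$ on $M$ with the weight
\begin{equation}\label{W}
W(x,u)=\sqrt{1-|x|^2}\,\bigl(1-(u\cdot x)^2\bigr)^{-N/2}.
\end{equation}
This is the weight that occurs in \cite[Sections 5--7]{LZ22}. For $g\in\R^N$ and $|s|<1$ we have
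\begin{equation}\label{radial}
\E\,e^{s^2|g|^2/2}=(1-s^2)^{-N/2}.
\end{equation}
In particular,
\begin{equation}\label{Wone}
\int_{\Sp^{N-1}}W(x,u)\dd\sigma(u)=\sqrt{1-|x|^2}\ \E\,e^{(g\cdot x)^2/2}=1.
\end{equation}

\subsection{Translation along a geodesic}
Given a geodesic $L$, choose the basis so that $L\subset\operatorname{span}(e_0,e_1)$, and write
\[
X=(\cosh\rho\cosh s,\ \cosh\rho\sinh s,\ w),\qquad w\in\R^{N-1},\quad |w|=\sinh\rho.
\]
We call $w$ the transversal coordinate of $X$ with respect to $L$. For $u=(u_1,u')$ with $u_1\neq0$, take $\Xi=u_1(\sinh t\,e_0+\cosh t\,e_1)+u'$. The induced metric is $-u_1^2\mathrm dt^2+g_{\Sp^{N-1}}$. The equation $\ip\Xi X=0$ reads
\[
t=s+\operatorname{arsinh}\frac{u'\cdot w}{u_1\cosh\rho}=:F_u(X),
\]
and $|\ip XY|=\cosh\rho\cosh(t-s)$. The weight in \eqref{area} is now
\begin{equation}\label{Waxis}
\Bigl(1+|w|^2+\frac{(u'\cdot w)^2}{u_1^2}\Bigr)^{-1/2}.
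\end{equation}

\subsection{Splitting the total absolute curvature}
Let $\Omega$ be the convex hull of $f(M)$ and $\hat\Omega$ its image in the Klein model. For almost every $u$, the function $u\cdot x$ has a unique maximum point $x(u)$ on $\hat\Omega$. Define
\[
T(\Omega)=\int_{\Sp^{N-1}}W(x(u),u)\dd\sigma(u),\qquad C=\cosh(\operatorname{diam}\Omega).
\]
With $(g_1,g)\in\R\times\R^{N-1}$, define also
\begin{equation}\label{v}
v(L)=\E\min_{X\in\Omega}\Bigl(1+|w|^2+\frac{(g\cdot w)^2}{g_1^2}\Bigr)^{-1/2},
\qquad v=\max\Bigl\{C^{-1/2},\ \sup_Lv(L)\Bigr\}.
\end{equation}

\begin{prop}\label{split}
The number $T(\Omega)$ does not depend on the origin of the Klein model, and
\[
\tau(f)\geq2T(\Omega)+(\gamma(M)-2)\,v.
\]
\end{prop}
\begin{proof}
If $\ip\xi f$ does not change sign on $M$, let $\chi(p,\xi)$ be the reciprocal of the number of its zeros, with $1/\infty=0$. Otherwise let $\chi(p,\xi)=0$. This is a Borel function with values in $[0,1]$. For a Morse function $F_u\circ f$ of either family, the values of $\chi$ add up to one over the global maxima and to one over the global minima. They vanish at all other critical points. By \eqref{area} and \eqref{W}, $\int\chi\dd\kappa=2T(\Omega)$, which proves the first assertion. The values of $1-\chi$ add up to at least $\gamma(M)-2$. Hence \eqref{Waxis} gives, for every $L$,
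\[
\int(1-\chi)\dd\kappa\geq(\gamma(M)-2)\,v(L).
\]

To obtain the same bound with $C^{-1/2}$ we use Jung's argument. Let $e_0$ be the center and $\rho_0$ the radius of a smallest ball containing $\Omega$. The directions from $e_0$ to the contact points have $0$ in their convex hull. So some convex combination of contact points satisfies $\sum\mu_iX^{(i)}=\cosh\rho_0\,e_0$. Taking Lorentzian norms,
\[
\cosh^2\rho_0=\sum_{i,j}\mu_i\mu_j\cosh d(X^{(i)},X^{(j)})\leq C.
\]
With this origin, $W\geq\sqrt{1-|x|^2}\geq C^{-1/2}$ on $\hat\Omega$, and we apply \eqref{area} once more.
\end{proof}

\section{Estimate of the convex hull}\label{sec:3}
Here we bound $T(\Omega)$ from below by the areas of the triangles in $\Omega$ with a given base. We begin with a Gaussian form of the known relation between the total curvature of a convex body and the measure of the planes of codimension two that meet it; compare \cite{S06}.

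\begin{lem}\label{crofton}
Let $G$ be a $2\times N$ matrix with independent standard Gaussian entries. Then
\[
T(\Omega)=1+\frac1{2\pi}\,\E\int_{G\hat\Omega}e^{|z|^2/2}\dd z.
\]
\end{lem}
\begin{proof}
Put $\omega(p)=e^{p^2/2}-p\int_0^pe^{q^2/2}\dd q$. Then $\omega-p\omega'=-\omega''=e^{p^2/2}$. We claim that a compact convex set $D\subset\R^2$ with support function $h(\theta)$ satisfies
\begin{equation}\label{planar}
\int_0^{2\pi}e^{h^2/2}\omega(h')\dd\theta=2\pi+\int_De^{|z|^2/2}\dd z.
\end{equation}
Suppose first that $\partial D$ is smooth and positively curved, and replace $D$ by $sD$. The two sides agree at $s=0$. After an integration by parts on the left, both have $s$-derivative
\[
\int_0^{2\pi}s\,h\,(h+h'')\,e^{s^2(h^2+h'^2)/2}\dd\theta.
\]
The general case follows by approximation, because the derivatives of the support functions converge boundedly almost everywhere.

Apply \eqref{planar} to $D=G\hat\Omega$. For fixed $\theta$, the vectors $g=G^T(\cos\theta,\sin\theta)$ and $g'=G^T(-\sin\theta,\cos\theta)$ are independent standard Gaussians. Almost surely $h=g\cdot x$ and $h'=g'\cdot x$, where $x=x(g/|g|)$. Gaussian integration by parts in $g'$ gives
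\[
\E_{g'}\,\omega(g'\cdot x)=(1-|x|^2)\,\E_{g'}\,e^{(g'\cdot x)^2/2}=\sqrt{1-|x|^2}.
\]
By \eqref{radial}, the left side of \eqref{planar} therefore has expectation $2\pi T(\Omega)$. All integrals converge absolutely, since $\hat\Omega$ is a compact subset of the open unit ball.
\end{proof}

Fix distinct points $A,B\in\Omega$, and let $w$ be the transversal coordinate with respect to the geodesic $AB$. Define
\begin{equation}\label{V}
a(X)=\operatorname{Area}(ABX)\,\frac{w}{|w|}\in\R^{N-1},\qquad
V=\sqrt{2\pi}\ \E\max_{X\in\Omega}g\cdot a(X),
\end{equation}
with $a(X)=0$ if $w=0$. By Sudakov's formula, $V$ is the first intrinsic volume of the convex hull of $a(\Omega)$.

\begin{prop}\label{hull}
We have $T(\Omega)\geq1+\dfrac{V}{2\pi}$.
\end{prop}
\begin{proof}
Place the origin of the Klein model on the geodesic $AB$, and write $x=(x_1,x')$, so that $x'=w/X_0$. Rotate $\R^2$ so that the first column of $G$ becomes $(r,0)$ with $r>0$. Then
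\[
Gx=(z_1,z_2)=(rx_1+g'\cdot x',\ g\cdot x'),
\]
where $r,g,g'$ are independent, $g$ and $g'$ are standard Gaussians in $\R^{N-1}$, and $r$ has density $re^{-r^2/2}$. Integrating first in $g'$ and then in $r$, we find
\begin{equation}\label{kernel}
\begin{aligned}
\E_{r,g'}\bigl[re^{z_1^2/2}\bigr]
&=\frac1{\sqrt{1-|x'|^2}}\int_0^\infty r^2\exp\Bigl(-\frac{r^2}2\,\frac{1-|x|^2}{1-|x'|^2}\Bigr)\dd r\\
&=\sqrt{\frac\pi2}\ \frac{1-|x'|^2}{(1-|x|^2)^{3/2}}.
\end{aligned}
\end{equation}

Let $\Lambda\subset\Omega$ be a finite set containing $A$. Choose measurably a point $X(g)\in\Lambda$ which maximizes $g\cdot a$, and let $\Delta(g)\subset\hat\Omega$ be the Klein image of the triangle $ABX(g)$. Since $g\cdot a(X(g))\geq0$, the set $G\Delta(g)$ lies in $\{z_2\geq0\}$, while $G\Delta(-g)$ lies in $\{z_2\leq0\}$. Lemma \ref{crofton} and the symmetry $g\mapsto-g$ yield
\[
T(\Omega)-1\geq\frac1\pi\,\E\int_{G\Delta(g)}e^{z_1^2/2}\dd z.
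\]
If $\Delta(g)$ is nondegenerate, it lies in the plane spanned by $e_1$ and $w=w(X(g))$. On this plane $G$ has Jacobian $r\,g\cdot w/|w|$, and the hyperbolic area element is $(1-|x|^2)^{-3/2}\mathrm dx$. The triangle does not depend on $r$ or $g'$, so \eqref{kernel} gives
\[
T(\Omega)-1\geq\frac{1-\max_{\hat\Omega}|x'|^2}{\sqrt{2\pi}}\ \E\max_{X\in\Lambda}g\cdot a(X).
\]
Now move the origin to infinity along $AB$. This changes neither $T(\Omega)$ nor $a$, and $x'=w/X_0\to0$ uniformly on $\Omega$. Finally let $\Lambda$ increase to a dense subset of $\Omega$.
\end{proof}

\section{Estimate of the remainder}\label{sec:4}
From now on $A$ and $B$ realize the diameter of $\Omega$, and $V$ is given by \eqref{V}. This section is devoted to the following bound.

\begin{prop}\label{key}
If $V<\pi$, then $v>\beta:=\dfrac{\pi-V}{2\pi}$.
\end{prop}

\subsection{A lower bound for $v(L)$}
\begin{lem}\label{mills}
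Let $w$ be the transversal coordinate with respect to $L$, and let $H(g)=\max_\Omega|g\cdot w|$. If $\E H\leq\sqrt{2/\pi}\,r$, then
\[
v(L)\geq\frac1{\sqrt{1+r^2}+0.72\,r}.
\]
\end{lem}
\begin{proof}
Since $\E|g\cdot w|=\sqrt{2/\pi}\,|w|$, we have $|w|\leq r$ on $\Omega$. For $h\geq0$ set
\[
\psi(h)=\E\frac{|g_1|}{\sqrt{g_1^2+h^2}}
=\sqrt{\frac2\pi}\,e^{h^2/2}\int_h^\infty e^{-q^2/2}\dd q
=\sqrt{\frac2\pi}\int_0^\infty e^{-hq-q^2/2}\dd q.
\]
The last expression shows that $\psi$ is convex and decreasing. With $t=r/\sqrt{1+r^2}$, Jensen's inequality gives
\[
\sqrt{1+r^2}\ v(L)\geq\E\,\psi\Bigl(\frac{H}{\sqrt{1+r^2}}\Bigr)\geq\psi\bigl(\sqrt{2/\pi}\,t\bigr).
\]
By Sampford \cite{Sa53}, the reciprocal of the Mills ratio $e^{h^2/2}\int_h^\infty e^{-q^2/2}\mathrm dq$ is convex, so $1/\psi$ is convex. Moreover $\psi(0)=1$ and $\psi(\sqrt{2/\pi})=0.584\ldots>1/1.72$. Hence $1/\psi(\sqrt{2/\pi}\,t)\leq1+0.72\,t$ for $0\leq t\leq1$, and the lemma follows.
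\end{proof}

\subsection{The position of $\Omega$}
If $C<\beta^{-2}$, then $v\geq C^{-1/2}>\beta$ and Proposition \ref{key} holds. We therefore assume for the rest of the section that $V<\pi$ and $C\geq\beta^{-2}$. Put
\[
R=\max_\Omega|a|,\qquad b=\tan\frac R2,\qquad\bar b=\tan\frac V2=\cot\pi\beta.
\]
Since $n\geq2$, the set $\Omega$ is not contained in a geodesic, so $R>0$. Since $0\in a(\Omega)$ and $\E(g\cdot a)_+=|a|/\sqrt{2\pi}$, we have $R\leq V$. Thus $0<\beta<\frac12$ and $b\leq\bar b$.

Let $2\ell=\operatorname{diam}\Omega$. We have $2\sinh^2\ell=C-1$ and $\coth^2\ell=\frac{C+1}{C-1}$. Using also $s\cot s\leq1-s^2/3$ on $(0,\frac\pi2)$, we get
\begin{equation}\label{elem}
\sinh^2\ell\geq\frac{1-\beta^2}{2\beta^2}\geq\frac32,\qquad
\coth\ell\leq\frac1{1-\beta^2},\qquad
\pi\beta\bar b\leq1-\beta^2.
\end{equation}
The first and the third of these imply
\begin{equation}\label{bs}
\frac{\bar b^2}{\sinh^2\ell}\leq\frac2{\pi^2}.
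\end{equation}

Choose the basis so that $A,B=\cosh\ell\,e_0\mp\sinh\ell\,e_1$, and put $\nu(X)=X_0/\cosh\ell$. The classical formula for the area of a hyperbolic triangle is
\[
\tan\frac{\operatorname{Area}(ABX)}2=\frac{|w|\sinh d(A,B)}{1+\cosh d(A,B)+\cosh d(A,X)+\cosh d(B,X)}.
\]
In our coordinates it becomes
\begin{equation}\label{lexell}
|w|=(1+\nu)\coth\ell\,\tan\frac{|a(X)|}2.
\end{equation}

\begin{lem}\label{nu}
On $\Omega$ we have $0<\nu<\frac43$.
\end{lem}
\begin{proof}
Suppose that $y=\nu(X)-1>0$. Both $d(A,X)$ and $d(B,X)$ are at most $2\ell$, which means that
\[
|X_1|\sinh\ell\leq\sinh^2\ell-y\cosh^2\ell.
\]
In particular $y\leq\tanh^2\ell$. So $y<1$, and $y\leq\frac25\sinh^2\ell$ by \eqref{elem}. It follows that
\[
|w|^2=X_0^2-X_1^2-1\geq\coth^2\ell\,\bigl(4y\sinh^2\ell-y^2\bigr)\geq\tfrac{18}5\,y\coth^2\ell\,\sinh^2\ell.
\]
On the other hand, $|w|\leq(2+y)\,\bar b\coth\ell$ by \eqref{lexell}. With \eqref{bs} we obtain
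\[
\frac y{(2+y)^2}\leq\frac5{9\pi^2}<\frac3{49}.
\]
The left side increases on $[0,1]$ and equals $\frac3{49}$ at $y=\frac13$. Hence $y<\frac13$.
\end{proof}

\subsection{The choice of the geodesic}
The set $\Omega$ may lie on one side of $AB$, and then $AB$ is too far from its remote points for our purpose. We move $AB$ towards the apex of a largest triangle. This rests on Lexell's theorem, which is contained in \eqref{lexell}: in a half-plane, the apexes of the triangles with a given base and area lie at a constant distance from a geodesic.

\begin{lem}\label{shift}
There is a geodesic $L$ which satisfies the hypothesis of Lemma \ref{mills} with
\[
r=\frac76\coth\ell\ \max\Bigl\{V,\ \frac{\bar b}{\sqrt{1-c}}\Bigr\},\qquad c=0.156.
\]
\end{lem}
\begin{proof}
After a rotation of $\R^{N-1}$ we may assume that $Re_2\in a(\Omega)$. Let $\lambda=7b/(8\sinh\ell)$. By \eqref{bs},
\begin{equation}\label{lam}
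\lambda^2\leq\frac{49}{32\pi^2}\,\frac{b^2}{\bar b^2}\leq c\,\frac{b^2}{\bar b^2}<1.
\end{equation}
Put $m=\sqrt{1-\lambda^2}$ and replace $e_0,e_2$ by $\tilde e_0=(e_0+\lambda e_2)/m$ and $\tilde e_2=(e_2+\lambda e_0)/m$. Let $L$ be the geodesic in $\operatorname{span}(\tilde e_0,e_1)$. The transversal coordinate with respect to $L$ is
\begin{equation}\label{wtilde}
\tilde w=m^{-1}J(w-\lambda X_0e_2),\qquad J=\operatorname{diag}(1,m,\dots,m).
\end{equation}

The convex set $P=\frac bR\operatorname{conv}a(\Omega)$ contains the segment $[0,be_2]$. By the convexity of the tangent it also contains $q(X)=\tan(|a(X)|/2)\,w/|w|$ for each $X\in\Omega$. Using \eqref{lexell}, we write
\[
w-\lambda X_0e_2=\coth\ell\,\Bigl[(1+\nu)\,q(X)+\Bigl(\frac43-\nu\Bigr)\frac78\,be_2-\frac76\,be_2\Bigr].
\]
The coefficients $1+\nu$ and $\frac43-\nu$ are positive by Lemma \ref{nu}, and their sum is $\frac73$. Therefore
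\begin{equation}\label{incl}
w-\lambda X_0e_2\in\tfrac73\coth\ell\cdot P_0,\qquad P_0=P-\tfrac b2e_2.
\end{equation}
Let $h$ be the support function of $P_0$. As $\pm\frac b2e_2\in P_0$, both $h(g)$ and $h(-g)$ are at least $\frac b2|g\cdot e_2|$. By \eqref{V}, each has expectation $bV/(R\sqrt{2\pi})$. Thus
\[
\E\max_{y\in P_0}|g\cdot y|\leq\E\Bigl[h(g)+h(-g)-\frac b2|g\cdot e_2|\Bigr]=\sqrt{\frac2\pi}\ \frac{b\,(2V-R)}{2R}.
\]
The vector $g$ has the law of $Jg$ plus an independent centered Gaussian vector. By Jensen's inequality, the left side does not increase when $g$ is replaced by $Jg$. Combining this with \eqref{lam}--\eqref{incl}, we arrive at
\begin{equation}\label{ratio}
\E\max_\Omega|g\cdot\tilde w|\leq\sqrt{\frac2\pi}\cdot\frac76\coth\ell\cdot\frac{2V-R}{Q(R)},
\qquad Q(s)=\Bigl(s^2\cot^2\frac s2-\frac{c\,s^2}{\bar b^2}\Bigr)^{1/2}.
\end{equation}

On $[0,V]$ the two functions $s\cot\frac s2\pm\sqrt c\,s/\bar b$ are positive and concave. Hence so is their geometric mean $Q$. The quotient of a positive affine function by a positive concave function takes its maximum at an endpoint. The values of $(2V-s)/Q(s)$ at $s=0$ and $s=V$ are $V$ and $\bar b/\sqrt{1-c}$. So \eqref{ratio} proves the lemma.
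\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $L$ and $r$ from Lemma \ref{shift}. We have $V=\pi(1-2\beta)$ and $7/(6\pi\sqrt{1-c})<0.41$. Hence \eqref{elem} gives
\[
\beta r\leq\max\Bigl\{\frac{7\pi}6\,\frac{\beta(1-2\beta)}{1-\beta^2},\ 0.41\Bigr\}.
\]
On $[0,\frac12]$ the function $\beta(1-2\beta)/(1-\beta^2)$ increases to the value $1-\frac{\sqrt3}2$ at $\beta=2-\sqrt3$ and then decreases. At $\beta=0.4$ it equals $\frac2{21}$. So $\beta r\leq0.492$ always, and $\beta r\leq0.41$ when $\beta\geq0.4$. By Lemma \ref{mills},
\[
\frac\beta{v(L)}\leq\sqrt{\beta^2+(\beta r)^2}+0.72\,\beta r.
\]
For $\beta\leq0.4$ the right side is at most $\sqrt{0.4^2+0.492^2}+0.72\cdot0.492<0.99$. For $0.4\leq\beta<0.5$ it is at most $\sqrt{0.5^2+0.41^2}+0.72\cdot0.41<0.95$. In both cases $v\geq v(L)>\beta$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:5}
Propositions \ref{split} and \ref{hull} give
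\begin{equation}\label{main}
\tau(f)\geq2+\frac V\pi+(\gamma(M)-2)\,v.
\end{equation}
Assume that $\gamma(M)\geq3$. If $V\geq\pi$, then $\tau(f)>3$, because $v>0$. If $V<\pi$, then $V/\pi=1-2\beta$ with $0<\beta<\frac12$, and Proposition \ref{key} turns \eqref{main} into
\[
\tau(f)>3+(\gamma(M)-4)\,\beta.
\]
Hence $\tau(f)>3$ when $\gamma(M)\geq4$, and $\tau(f)>\frac52$ when $\gamma(M)=3$. By Reeb's theorem, a closed manifold with $\gamma(M)=2$ is homeomorphic to a sphere. This proves Theorem \ref{thm1}.\qed

\begin{proof}[Proof of Corollary \ref{cor1}]
We must exclude $\gamma(M)=3$. In that case, by Eells and Kuiper \cite{EK62}, $n\in\{4,8,16\}$ and the three critical points have indices $0,\frac n2,n$. This settles (i).

Poincar\'e duality gives $H^*(M;\mathbb Z_2)=\mathbb Z_2[\alpha]/(\alpha^3)$ with $\deg\alpha=\frac n2$. By Wu's formula the total Stiefel--Whitney class of $M$ is $1+\alpha+\alpha^2$. That of the normal bundle is its inverse $1+\alpha$, so $N-n\geq\frac n2$.

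The only case left in (ii) is $n=4$, $N=6$. Then $M$ is simply connected with $H^2(M;\mathbb Z)=\mathbb Z$, and we orient it so that the intersection form is positive definite. The signature theorem gives $p_1(M)=3$. The normal bundle is an orientable plane bundle, and its Euler class $e$ satisfies $p_1(M)=-e^2\leq0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:6}
The Betti numbers of $\Sp^k\times\Sp^{n-k}$ add up to four, so $\tau>3$ by Theorem \ref{thm1}. We now construct embeddings whose curvature concentrates at the vertices of an almost ideal triangle. Here $N=n+1$. After exchanging the factors if necessary, we may assume that $k\leq n-2$.

\subsection{The embeddings}
Let $A_1,A_2,A_3\in\R^2$ have the same length $\varrho\in(0,1)$ and sum zero. Let $\theta_1,\theta_2,\theta_3\in\Sp^k$ have sum zero. For small $\varepsilon>0$ define on $\Sp^k$
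\[
c_i(\theta)=1-\Bigl(\frac32-\sqrt\varepsilon\Bigr)\frac\varepsilon{\varepsilon+1+\theta\cdot\theta_i}.
\]
Then $-\frac12+\sqrt\varepsilon\leq c_i<1$. The only critical points of $c_i$ are its minimum $-\theta_i$ and its nondegenerate maximum $\theta_i$. The caps $U_i$ of radius $\pi/6$ about $-\theta_i$ are disjoint, and outside $U_i$ we have $c_i=1+O(\varepsilon)$ in $C^1$. Consequently
\[
c_1c_2+c_2c_3+c_3c_1\geq2\sqrt\varepsilon-O(\varepsilon)>0,
\]
which shows that the points $c_i(\theta)A_i$ are affinely independent for every $\theta$.

Let $\Delta=\{\lambda\in\R^3:\lambda_i>0,\ \sum\lambda_i=1\}$. For $0<\eta<\frac1{27}$ put
\[
\Sigma_\eta=\{(\lambda,z)\in\Delta\times\R^{n-k-1}:\ \lambda_1\lambda_2\lambda_3-|z|^2=\eta\}.
\]
The corresponding superlevel set is compact and contains a single critical point, which is a nondegenerate maximum. So $\Sigma_\eta$ is diffeomorphic to $\Sp^{n-k}$. For $\delta>0$ define $F:\Sp^k\times\Sigma_\eta\to\R^2\times\R^{k+1}\times\R^{n-k-2}$ by
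\[
F(\theta,\lambda,z)=\Bigl(\sum_i\lambda_ic_i(\theta)A_i,\ \ \delta(1+z_1)\theta,\ \ \delta z_2,\dots,\delta z_{n-k-1}\Bigr).
\]
Since $|z|<1$, the last $n-1$ coordinates determine $(\theta,z)$ smoothly, and the first two then determine $\lambda$. Thus $F$ is an embedding. For small $\delta$ its image lies in the ball of radius $(1+\varrho)/2$, and we regard it as a hypersurface in the Klein model.

The critical set of $u\cdot F$ is semialgebraic, with a description whose size and degrees depend only on $n$. The number of its connected components is therefore bounded by a constant $m_n$; see \cite[Section 9.3]{BCR}. When $u\cdot F$ is a Morse function, it has at most $m_n$ critical points.

\subsection{The critical points}
Identify $A_i$ with $(A_i,0)\in\R^{n+1}$. Fix $u\in\Sp^n$ such that the numbers $p_i=u\cdot A_i$ are distinct, say $p_1>p_2>p_3$. Their sum is zero. We let first $\delta\to0$, then $\eta\to0$, and then $\varepsilon\to0$.

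\begin{lem}\label{crit}
In this iterated limit, exactly one critical point of $u\cdot F$ has image tending to $A_1$, and exactly one has image tending to $A_3$. The images of all the others tend to $A_2$.
\end{lem}
\begin{proof}
As $\delta\to0$, the function $u\cdot F$ converges in $C^2$ to $\Phi=\sum\lambda_iq_i(\theta)$, where $q_i=p_ic_i$. It suffices to prove the statement for $\Phi$, together with the nondegeneracy of the two distinguished critical points.

By affine independence, the $q_i(\theta)$ are never all equal. The oval $\Gamma_\eta=\{\lambda\in\Delta:\lambda_1\lambda_2\lambda_3=\eta\}$ has positive curvature. So $\Phi$ has exactly two critical points on each fiber $\{\theta\}\times\Sigma_\eta$. Both are nondegenerate, both have $z=0$, and they are the maximum and the minimum of $\lambda\cdot q(\theta)$ on $\Gamma_\eta$. Let $h^+(\theta)$ and $h^-(\theta)$ be these extreme values. The critical points of $\Phi$ correspond to those of $h^+$ and $h^-$, and the correspondence preserves nondegeneracy. We treat $h^+$. Replacing $u$ by $-u$ gives the result for $h^-$, with $A_3$ in place of $A_1$.

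As $\eta\to0$, the critical points of $h^+$ accumulate only at pairs $(\theta,\lambda)\in\Sp^k\times\overline\Delta$ such that
\begin{equation}\label{limit}
\sum_i\lambda_i\nabla q_i(\theta)=0,\qquad\lambda_i=0\ \text{ whenever }\ q_i(\theta)<\max_jq_j(\theta).
\end{equation}
We solve \eqref{limit} for small $\varepsilon$.

Suppose that $\theta\notin U_1$. Then $q_1=p_1+O(\varepsilon)$. For $j=2,3$ we have $q_j\leq\max\{p_j,-p_j/2\}<p_1$, because $-p_j/2$ is the mean of the other two $p_i$. Hence $\lambda=(1,0,0)$ and $\theta=\theta_1$.

Suppose that $\theta\in U_1$. Then $q_2=p_2+O(\varepsilon)>q_3$, so $\lambda_3=0$. If $\lambda_1>0$, then $c_1\geq p_2/p_1-O(\varepsilon)$. Since $p_2/p_1>-\frac12$, this excludes $\theta=-\theta_1$. So $\nabla q_1\neq0$, and \eqref{limit} forces $\lambda_2>0$ and $q_1=q_2$. Thus $c_1$ tends to $p_2/p_1\in(-\frac12,1)$. It follows that $1+\theta\cdot\theta_1$ is comparable to $\varepsilon$, and that $|\nabla c_1|$ is comparable to $\varepsilon^{-1/2}$. Since $\nabla c_2=O(\varepsilon)$, we get $\lambda_1=O(\varepsilon^{3/2})$. So $\sum\lambda_ic_iA_i\to A_2$ for all solutions with $\theta\in U_1$.

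It remains to count the critical points near $\theta_1$, where $q_1>q_2,q_3$. Substitute $\lambda_j=\sqrt\eta\,\mu_j$ for $j=2,3$. Then
\[
\lambda\cdot q=q_1-\sqrt\eta\,\bigl[(q_1-q_2)\mu_2+(q_1-q_3)\mu_3\bigr],\qquad
\mu_2\mu_3\bigl(1-\sqrt\eta\,(\mu_2+\mu_3)\bigr)=1.
\]
At $\eta=0$ the expression in square brackets has a nondegenerate minimum on the positive branch of $\mu_2\mu_3=1$. By the implicit function theorem, this minimum persists and depends smoothly on $(q,\sqrt\eta)$. It gives a local maximum of $\lambda\cdot q$ on $\Gamma_\eta$, which is the global one. Hence $h^+=q_1+O(\sqrt\eta)$ in $C^2$ near $\theta_1$. For small $\eta$, the function $h^+$ therefore has exactly one critical point there, and it is nondegenerate. Its image tends to $c_1(\theta_1)A_1$, and then to $A_1$.
\end{proof}

\subsection{Passage to the limit}
Take the three limits along sequences. For almost every $u$, all the functions $u\cdot F$ involved are Morse functions. By \eqref{area}, $\tau(F)$ is the integral over $u$ of the sum of $W(F,u)$ over the critical points of $u\cdot F$. For fixed $\varrho$ this sum is uniformly bounded. Let $S_i$ be the set of those $u$ for which $u\cdot A_i$ is the middle one of the three values. Lemma \ref{crit} and Fatou's lemma, applied three times, give
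\[
\limsup_{\varepsilon\to0}\,\limsup_{\eta\to0}\,\limsup_{\delta\to0}\,\tau(F)
\leq\sum_{i=1}^3\Bigl(\int_{\Sp^n}W(A_i,u)\dd\sigma+m_n\int_{S_i}W(A_i,u)\dd\sigma\Bigr).
\]
On $S_i$ we have $|u\cdot A_i|\leq\frac12$. By \eqref{W} and \eqref{Wone}, the right side is at most
\[
3+3m_n\Bigl(\frac43\Bigr)^{\frac{n+1}2}\sqrt{1-\varrho^2}.
\]
Letting $\varrho\to1$ proves Theorem \ref{thm2}.\qed

\end{document}
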